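\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\newcommand{\dd}{\mathrm d}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\bM}{\mathbf M}
\newcommand{\cL}{\mathcal L}
\newcommand{\g}{\mathfrak g}
\title{The slow bond problem for the KPZ equation and for weakly asymmetric exclusion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that a point source of any positive strength changes the growth velocity of the KPZ equation. This is the positive-temperature form of the slow bond problem of Janowsky and Lebowitz, which Basu, Sidoravicius and Sly solved for TASEP. We also derive this equation from ASEP with a local defect whose rates may depend on the configuration, and we compute the strength of the source. We deduce that every defect of positive strength, in particular every slow bond, strictly lowers the long-time current of ASEP on $\Z$ at each sufficiently small fixed asymmetry. The defect need not preserve attractiveness, duality, or any explicit invariant measure.
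\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
The \emph{KPZ equation with a point source} describes an interface that grows at a different rate at one location \cite{WT}. For $\kappa\in\R$ and a space-time white noise $\xi$, it reads
\begin{equation}\label{eq:kpz}
\partial_t\mathbf h=\tfrac12\partial_X^2\mathbf h+\tfrac12|\partial_X\mathbf h|^2+\kappa\boldsymbol\delta_0+\xi,\qquad (t,X)\in(0,\infty)\times\R.
\end{equation}
Its Cole--Hopf solution is $\mathbf h=\log\bZ^\kappa$, where
\begin{equation}\label{eq:she}
\partial_t\bZ^\kappa=\tfrac12\partial_X^2\bZ^\kappa+\kappa\boldsymbol\delta_0\bZ^\kappa+\bZ^\kappa\xi .
\end{equation}
With $\mathsf p$ the Gaussian heat kernel and $\mu$ the initial measure, \eqref{eq:she} means
\begin{equation}\label{eq:mild}
\bZ^\kappa_t(X)=\mathsf p_t*\mu(X)+\kappa\int_0^t\mathsf p_{t-s}(X)\bZ^\kappa_s(0)\dd s+\int_0^t\!\!\int_\R\mathsf p_{t-s}(X-X')\bZ^\kappa_s(X')\,\xi(\dd s\,\dd X').
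\end{equation}
Thus $\bZ^\kappa$ is the partition function of a continuum directed polymer that earns $\kappa$ times its local time on a line.

For $\kappa=0$, the interface moves with velocity $-1/24$ \cite{ACQ}. The \emph{slow bond problem}, also called the columnar defect problem, asks whether every $\kappa>0$ changes this velocity, or whether the noise hides weak defects. The question is marginal. By time $t$ the unperturbed polymer has local time of order $t^{1/3}$ on the line, and its free energy also fluctuates on the scale $t^{1/3}$. Janowsky and Lebowitz \cite{JL} posed the problem for exclusion processes, where it asks whether one slightly slower bond lowers the maximal current. The physics literature gave conflicting answers; see \cite{TL,BK,HN,HTN}.

Basu, Sidoravicius and Sly \cite{BSS} proved that the threshold is zero for TASEP and for Poissonian last passage percolation. Sarkar, Sly and Zhang \cite{SSZ} then showed that for TASEP the effect is smaller than any power of the defect strength. These works use the geometry of last passage percolation. At positive temperature, the closest result that we know is due to Alexander and Y\i ld\i r\i m \cite{AY}. It concerns lattice polymers and gives pinning in a regime that corresponds to large $\kappa$.

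\emph{We prove that every $\kappa>0$ changes the velocity of \eqref{eq:kpz}, and we transfer this to exclusion processes with jumps in both directions and a general local defect.} The particle systems are the following.
\begin{itemize}
\item Particles on $\Z$ jump right at rate $\frac12(N^2+N^{3/2})$ and left at rate $\frac12(N^2-N^{3/2})$, subject to exclusion.
\item On finitely many bonds, both rates are multiplied by a positive constant, which may depend on the bond.
\item On these bonds, we also add $N^{3/2}$ times an arbitrary local function of the configuration.
\end{itemize}
Theorem \ref{theorem:pin} is the result for \eqref{eq:kpz}. Theorem \ref{theorem:conv} shows that the particle system converges to \eqref{eq:she} with an explicit $\kappa$. Theorem \ref{theorem:current} shows that if $\kappa>0$, then the current is strictly reduced for each large \emph{fixed} $N$, in infinite volume and as $t\to\infty$. Earlier SPDE limits for inhomogeneous ASEP rely on special structure. In \cite{FGS} the defect is tuned so that Bernoulli measures stay invariant, and in \cite{CT} the G\"artner transform linearizes the dynamics exactly.

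Neither property holds for our defects, and we use instead the main idea of Yang's work on open ASEP \cite{Y}. There, the G\"artner transform solves a linear equation up to a local function of order $N$ at the boundary. On time scales slightly longer than $N^{-2}$, the semigroup is close to that of the symmetric dynamics. So this function can be replaced by its mean under a product measure, even though that measure is not invariant. We apply the same reasoning at the defect, where it produces $\kappa\boldsymbol\delta_0$. Two things are different here. No reservoir fixes the local density, so we read it off from the regularity of the G\"artner transform, as is done in the bulk in \cite{DT,Y}. Also, we need the replacement uniformly over initial configurations, so that it can be iterated in time without attractiveness.

The proof of Theorem \ref{theorem:pin} takes its strategy from \cite{BSS}: average over the position of the line, and improve the optimal path by detours on many scales. We carry this out in the directed landscape \cite{DOV}, using \cite{Wu} and \cite{DSV}. There the multiscale argument becomes a self-improving inequality. If the line rewards paths at rate $g\geq\kappa$, then it rewards them at rate $g+c(\kappa)$. The rate is therefore infinite.

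\subsection{What is not proved}
In Theorem \ref{theorem:current}, how large $N$ must be depends on the defect. We do not treat arbitrarily weak defects at one prescribed asymmetry, and we do not prove a matching lower bound on the current.

\section{The models and results}
\subsection{The KPZ equation with a point source}
For $p=(y,s)$ and $q=(x,t)$ with $s<t$, let $\bZ(p;q)$ be the fundamental solution of \eqref{eq:she} with $\kappa=0$. It has a positive continuous version that satisfies the Chapman--Kolmogorov equation \cite{AKQ,AJRS}. For a source at $b\in\R$, set
\begin{equation}\label{eq:dyson}
\bZ^{\kappa,b}(p;q):=\sum_{n\geq0}\kappa^n\int_{s<t_1<\dots<t_n<t}\bZ(p;b,t_1)\bZ(b,t_1;b,t_2)\cdots\bZ(b,t_n;q)\,\dd t_1\cdots\dd t_n .
\end{equation}
The factors are independent, and $\|\bZ(p;q)\|_2\lesssim\mathsf p_{t-s}(x-y)$ for bounded $t-s$. So the series converges in $L^2$. It also satisfies the Chapman--Kolmogorov equation. Inserting the mild equation for the last factor shows that $\bZ^\kappa:=\bZ^{\kappa,0}$ is the fundamental solution of \eqref{eq:mild}. For $\kappa\geq0$, define
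\[
\Lambda(t):=\int_0^1\!\!\int_0^1\E\log\bZ^\kappa(y,0;x,t)\,\dd y\,\dd x,\qquad \g(\kappa):=\tfrac1{24}+\lim_{t\to\infty}\tfrac{\Lambda(t)}t=\tfrac1{24}+\sup_{t>0}\tfrac{\Lambda(t)}t .
\]
The function $\Lambda$ is superadditive: restrict the Chapman--Kolmogorov integral to $[0,1]$ and apply Jensen's inequality. The limit is finite because $\E\bZ^\kappa$ grows at most exponentially.

\begin{theorem}\label{theorem:pin}
For every $\kappa>0$ we have $\g(\kappa)>0$. In particular,
\[
\liminf_{t\to\infty}t^{-1}\E\log\bZ^\kappa(0,0;0,t)\geq-\tfrac1{24}+\g(\kappa)>-\tfrac1{24}.
\]
\end{theorem}

\subsection{ASEP with a local defect}
Configurations are $\eta\in\{\pm1\}^\Z$, and $\eta_x=1$ means that $x$ is occupied. A \emph{defect} consists of an integer $R\geq1$, constants $r_x>0$, and functions $\mathfrak d_x$ of $(\eta_y)_{|y|\leq R}$, such that $r_x=1$ and $\mathfrak d_x=0$ for $|x|\geq R$. It does not depend on $N$. Put $\e:=N^{-1/2}$. For $N$ large, the generator is
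\begin{equation}\label{eq:gen}
\mathsf L f[\eta]:=\sum_{x\in\Z}c_x[\eta]\big(f[\eta^{x,x+1}]-f[\eta]\big),\qquad c_x[\eta]:=\tfrac12N^2\Big\{r_x\big(1+\e\tfrac{\eta_x-\eta_{x+1}}2\big)+\e\,\mathfrak d_x[\eta]\Big\},
\end{equation}
where $\eta^{x,x+1}$ is $\eta$ with the spins at $x$ and $x+1$ exchanged. Let $\mathbb P^0$ be the product measure with mean-zero spins. It is in general not invariant for \eqref{eq:gen}. The \emph{strength} of the defect is
\begin{equation}\label{eq:kappa}
\kappa:=\sum_x\frac{1-r_x+\E^0\{\mathfrak d_x[\eta](\eta_{x+1}-\eta_x)\}}{2r_x}.
\end{equation}

Let $J_t$ be the net number of particles that have crossed from $0$ to $1$ by time $t$. Define the height by $h_t(0)=-2J_t$ and $h_t(x)-h_t(x-1)=\eta_{t,x}$. The G\"artner transform (see \cite{BG}) is
\[
Z_t(x):=\exp\{\theta h_t(x)+\nu t\},\qquad \theta:=\tfrac12\log\tfrac{1+\e}{1-\e},\qquad \nu:=N^2\big(1-\sqrt{1-\e^2}\big).
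\]

\begin{theorem}\label{theorem:conv}
Take deterministic initial configurations and constants $a_N>0$. Suppose that the measures $a_NN^{-1}\sum_xZ_0(x)\boldsymbol\delta_{x/N}$ converge vaguely to $\mu$, and that their integrals of $e^{-a|X|}$ are bounded for some $a>0$. Then $a_NZ_t(\lfloor NX\rfloor)$ converges, in finite-dimensional distributions on $(0,\infty)\times\R$, to the solution of \eqref{eq:mild} with $\kappa$ given by \eqref{eq:kappa}.
\end{theorem}

Without a defect, $J_t/t\to\frac14N^{3/2}$ both for the step initial condition $h_0(x)=-|x|$ and for $\eta_0\sim\mathbb P^0$.

\begin{theorem}\label{theorem:current}
Fix a defect with $\kappa>0$, and fix $\delta\in(0,\g(\kappa))$. There is $N_0$ such that, for every $N\geq N_0$ and for either of these two initial conditions, almost surely
\begin{equation}\label{eq:current}
\limsup_{t\to\infty}\frac{J_t}t\leq\tfrac14N^{3/2}-\tfrac12\big(\g(\kappa)-\delta\big)N^{1/2}.
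\end{equation}
\end{theorem}

Multiplying both rates of one bond by $r<1$ gives $\kappa=\frac12(r^{-1}-1)>0$. Lowering only the right jump rate of one bond, by $\frac12\alpha N^{3/2}$, gives $\kappa=\alpha/4$. These two systems are attractive and the step maximizes $J_t$, so for them \eqref{eq:current} holds for every initial configuration.

\subsection{Outline}
Section \ref{section:eq} gives the equation for $Z$. Section \ref{section:limit} proves moment bounds and reduces Theorem \ref{theorem:conv} to two stochastic estimates, which are proved in Section \ref{section:stoch}. Section \ref{section:pin} proves Theorem \ref{theorem:pin} and does not depend on Sections \ref{section:eq}--\ref{section:stoch}. Section \ref{section:current} proves Theorem \ref{theorem:current}.

\subsection{Notation}
Constants in $\lesssim$ and $O(\cdot)$ may depend on the defect, on a time horizon $T$, and on the Lipschitz constants of the weights below. They never depend on $N$ or on the initial configuration. We write $\|\cdot\|_2$ for the norm in $L^2(\mathbb P)$, $\Delta$ for the discrete Laplacian, and $\eta_B:=\prod_{x\in B}\eta_x$. Finally,
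\[
\langle Y,\varphi\rangle:=\frac1N\sum_x r_x^{-1}Y(x)\varphi(x/N),\qquad w(X):=\frac1{\cosh(aX)},
\]
where $a>0$ is fixed.

\section{Evolution equation for $Z$}\label{section:eq}
\begin{lemma}
Let $D:=\frac12\sqrt{1-\e^2}$. Then $Y=Z$ solves
\begin{equation}\label{eq:lin}
\dd Y_t(x)=DN^2r_x\Delta Y_t(x)\dd t+NV_x[\eta_t]Y_t(x)\dd t+Y_{t-}(x)\dd Q_t(x).
\end{equation}
Here $V_x=0$ for $|x|\geq R$, and otherwise $V_x=\frac12(1-r_x)+\frac12\mathfrak d_x(\eta_{x+1}-\eta_x)+O(\e)$. The $Q(x)$ are orthogonal martingales with jumps $e^{\pm2\theta}-1$. Their predictable brackets have densities $O(N)$. For $|x|\geq R$ the density is $N(1-\eta_x\eta_{x+1}+O(\e))$.
\end{lemma}
\begin{proof}
An exchange at $\{x,x+1\}$ multiplies $Z(x)$ by $e^{\theta(\eta_{x+1}-\eta_x)}$ and changes no other value. Let $Q(x)$ be the compensated sum of these relative jumps. The claims about $Q$ follow from $\theta=\e+O(\e^3)$. Since $De^{\pm\theta}=\frac12(1\pm\e)$, checking the four values of $(\eta_x,\eta_{x+1})$ gives
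\[
\tfrac12\big(1+\e\tfrac{\eta_x-\eta_{x+1}}2\big)\big(e^{\theta(\eta_{x+1}-\eta_x)}-1\big)+1-2D=D\big(e^{\theta\eta_{x+1}}+e^{-\theta\eta_x}-2\big).
\]
The right side is $D\Delta Z(x)/Z(x)$. Hence \eqref{eq:lin} holds with
\[
NV_x=(1-r_x)\nu+\tfrac12N^{3/2}\mathfrak d_x\big(e^{\theta(\eta_{x+1}-\eta_x)}-1\big).\qedhere
\]
\end{proof}

We regard \eqref{eq:lin} as a linear equation whose coefficients are supplied by the particle system. We solve it also from data $Y_0\geq0$ unrelated to $\eta_0$. With $H$ the heat kernel of Appendix \ref{section:hk}, its mild form is
\begin{equation}\label{eq:linmild}
\begin{split}
Y_t(x)={}&\frac1N\sum_yH_t(x,y)Y_0(y)+\int_0^t\sum_{|y|<R}H_{t-s}(x,y)V_y[\eta_s]Y_s(y)\dd s\\
&+\int_0^t\frac1N\sum_yH_{t-s}(x,y)Y_{s-}(y)\dd Q_s(y).
\end{split}
\end{equation}
For fixed $N$, Picard iteration gives a unique solution with second moments of at most exponential growth in $x$. It depends linearly on $Y_0$. It is nonnegative, because the off-diagonal coefficients of \eqref{eq:lin} are nonnegative and each jump multiplies one coordinate by a positive number.

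Let $Y^y$ be the solution whose initial datum is supported at $y$ and satisfies $\langle Y^y_0,w\rangle=1$. Put $\bM_t:=\langle Z_t,w\rangle$. If $\bM_0<\infty$, then
\begin{equation}\label{eq:decomp}
Z_t=\bM_0\sum_y\omega(y)Y^y_t,\qquad \omega(y):=\frac{Z_0(y)w(y/N)}{Nr_y\bM_0},\qquad\sum_y\omega(y)=1 .
\end{equation}
Summation by parts gives the weak form
\begin{equation}\label{eq:weak}
\begin{split}
\langle Y_t,\varphi\rangle=\langle Y_0,\varphi\rangle&+\int_0^t\frac1N\sum_xY_s(x)\,DN^2\Delta[\varphi(\cdot/N)](x)\,\dd s\\
&+\int_0^t\sum_{|x|<R}r_x^{-1}V_x[\eta_s]Y_s(x)\varphi(x/N)\,\dd s+\mathcal N_t(\varphi),
\end{split}
\end{equation}
where $\mathcal N_t(\varphi):=\int_0^t\langle Y_{s-}\dd Q_s,\varphi\rangle$ is a martingale.

\section{Moment estimates and identification of limit points}\label{section:limit}
\subsection{Moment estimates}
In this section and the next, $\eta_0$ and $Y_0\geq0$ are deterministic.

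\begin{lemma}\label{lemma:mom}
Let $\varpi>0$ be such that $\log\varpi$ is Lipschitz, and suppose $\langle Y_0,\varpi\rangle\leq1$. For $0<t\leq T$,
\begin{equation}\label{eq:mom}
A(t):=\sup_x\varpi(\tfrac xN)^2\E Y_t(x)^2\lesssim t^{-1},\qquad \bar A(t):=\frac1N\sum_x\varpi(\tfrac xN)^2\E Y_t(x)^2\lesssim t^{-1/2}.
\end{equation}
For $t,t'\in[\delta,T]$ and $|x-x'|\leq N$,
\begin{equation}\label{eq:holder}
\varpi(\tfrac xN)\|Y_t(x)-Y_{t'}(x')\|_2\lesssim_\delta\e|x-x'|^{1/2}+|t-t'|^{1/4}.
\end{equation}
\end{lemma}
\begin{proof}
Apply the It\^o isometry, Minkowski's inequality and Proposition \ref{prop:hk} to \eqref{eq:linmild}. The decay of $H$ absorbs the ratios of weights, and we get
\begin{align*}
A(t)&\lesssim\frac1t+\Big(\int_0^t\frac{A(s)^{1/2}}{(t-s)^{1/2}}\dd s\Big)^2+\frac1t\int_0^{t/2}\bar A(s)\dd s+\int_{t/2}^t\frac{A(s)}{(t-s)^{1/2}}\dd s,\\
\bar A(t)&\lesssim\frac1{t^{1/2}}+\Big(\int_0^t\frac{A(s)^{1/2}}{(t-s)^{1/4}}\dd s\Big)^2+\int_0^t\frac{\bar A(s)}{(t-s)^{1/2}}\dd s .
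\end{align*}
Let $M:=\sup_{t\leq T}e^{-\lambda t}(tA(t)+t^{1/2}\bar A(t))$. If $\lambda$ is a large constant, the integral terms contribute at most $M/2$ to $M$. Applied to the Picard iterates, this proves \eqref{eq:mom}.

For \eqref{eq:holder}, put $d:=|x-x'|/N+|t-t'|^{1/2}$. By Proposition \ref{prop:hk}, the difference of the two kernels at time lag $v$ gains a factor $1\wedge dv^{-1/2}$. By \eqref{eq:mom}, the initial term and the times $s\leq\delta/2$ contribute $O_\delta(d)$. The rest of the stochastic integral has weighted second moment $\lesssim_\delta\int_0^Tv^{-1/2}(1\wedge d^2v^{-1})\dd v\lesssim d$. The rest of the potential term has weighted norm $\lesssim_\delta\int_0^Tv^{-1/2}(1\wedge dv^{-1/2})\dd v\lesssim d^{1/2}$.
\end{proof}

For $Y^y$ we may use the weight
\begin{equation}\label{eq:weight}
\varpi(X)=w(X)e^{|X-y/N|}.
\end{equation}
The next lemma uses a stopping time argument in the spirit of Mueller \cite{M}.

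\begin{lemma}\label{lemma:log}
If $\langle Y_0,w\rangle=1$, then $\E\sup_{t\leq T}\langle Y_t,w\rangle\lesssim1$ and $\E|\log\langle Y_T,w\rangle|^2\lesssim1$.
\end{lemma}
\begin{proof}
Use \eqref{eq:weak} with $\varphi=w$. This is justified for $Y^y$ by \eqref{eq:weight}, and the resulting bound extends by linearity. We have $|w''|\lesssim w$. By \eqref{eq:mom}, the potential term and the bracket of $\mathcal N_t(w)$ are $O(t^{1/2})$ in $L^1$. The inequalities of Doob and Gronwall give
\[
\E\sup_{s\leq t}|\langle Y_s,w\rangle-1|\lesssim t^{1/4}.
\]
This proves the first claim and controls the positive part of the logarithm.

It also gives $t_0>0$, independent of $N$, $\eta_0$ and $Y_0$, such that $\langle Y_s,w\rangle>\frac12$ on $[0,t_0]$ with probability at least $\frac12$. Consider the successive times at which $\langle Y,w\rangle$ has fallen to at most half of its value at the previous such time. By the strong Markov property of $(\eta,Y)$ and linearity, each waiting time exceeds $t_0$ with conditional probability at least $\frac12$. So the number $n$ of these times in $[0,T]$ has uniform exponential tails. A single jump multiplies $\langle Y,w\rangle$ by at least $e^{-2\theta}\geq\frac12$. Hence $\langle Y_T,w\rangle\geq4^{-n-1}$.
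\end{proof}

\subsection{Identification of limit points}
Let $\mathsf L^{\rm sym}$ be the generator with rates $\frac12N^2r_x$. Set $k:=N^{1/4}$ and $\tau:=kN^{-2}$, and define
\[
\mathfrak e_x[\eta]:=\sum_{\emptyset\neq B\subseteq[x-R,x+R]}\big|e^{\tau\mathsf L^{\rm sym}}\eta_B\big|,\qquad
\mathcal E[Y]:=\E\int_0^T\Big(\big\langle Y_t\,\mathfrak e_\cdot[\eta_t],w\big\rangle+Y_t(0)\mathfrak e_0[\eta_t]\Big)\dd t .
\]
The function $\mathfrak e_x$ is bounded. The linear functional $\mathcal E$ measures how far the system is from $\mathbb P^0$ at the places where $Y$ has mass. The next two propositions are proved in Section \ref{section:stoch}.

\begin{prop}\label{prop:le}
There is a sequence $\alpha_N\to0$ such that $\mathcal E[Z]\leq\alpha_N\bM_0$ for all initial configurations.
\end{prop}

\begin{prop}\label{prop:stoch}
Suppose that $\langle Y_0,w\rangle$ is bounded and that $\mathcal E[Y]\to0$ as $N\to\infty$. Let $0<\delta<t\leq T$, let $\emptyset\neq B\subseteq[-R,R]$, and let $\varphi\in C_c(\R)$. Then, in probability,
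\[
\int_\delta^tY_s(0)\eta_{s,B}\,\dd s\to0\qquad\text{and}\qquad\int_\delta^t\frac1N\sum_x\varphi(\tfrac xN)Y_s(x)^2\eta_{s,x}\eta_{s,x+1}\,\dd s\to0 .
\]
\end{prop}

\begin{prop}\label{prop:id}
In the setting of Proposition \ref{prop:stoch}, suppose also that $\langle Y_0,\varphi\rangle\to\int\varphi\,\dd\mu$ for all $\varphi\in C_c(\R)$. Then $Y_t(\lfloor NX\rfloor)$ converges in finite-dimensional distributions on $(0,T]\times\R$ to the solution of \eqref{eq:mild}.
\end{prop}
\begin{proof}
By Lemma \ref{lemma:mom}, every subsequence has a further subsequence that converges in finite-dimensional distributions to an $L^2$-continuous field $\mathbf Y$. This field obeys the continuum version of \eqref{eq:mom}. By \eqref{eq:holder}, integrals of $Y$ and $Y^2$ over compact subsets of $(0,T]\times\R$ are approximated in $L^1$ by Riemann sums, uniformly in $N$. The same is true of integrals in space at a fixed time and of integrals in time at $x=0$. So all of these converge jointly in law. By \eqref{eq:mom}, the times $s\leq\delta$ contribute $O(\delta^{1/2})$ to the drift terms and to the bracket in \eqref{eq:weak}.

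Fix $\varphi\in C_c^\infty(\R)$. In the potential term, \eqref{eq:holder} lets us replace $Y_s(x)\varphi(x/N)$ by $Y_s(0)\varphi(0)$. By \eqref{eq:kappa}, the function $\sum_xr_x^{-1}V_x-\kappa$ equals $O(\e)$ plus a fixed linear combination of the $\eta_B$ with $\emptyset\neq B\subseteq[-R,R]$. By Proposition \ref{prop:stoch}, the potential term converges to $\kappa\varphi(0)\int_0^t\mathbf Y_s(0)\dd s$, and the bracket of $\mathcal N(\varphi)$ converges to $\int_0^t\!\int\varphi^2\mathbf Y_s^2\,\dd X\dd s$. The jumps of $\mathcal N(\varphi)$ are $O(\e\sup_t\langle Y_t,w\rangle)$, which vanishes by Lemma \ref{lemma:log}. Therefore
\[
\int\mathbf Y_t\varphi\,\dd X-\int\varphi\,\dd\mu-\int_0^t\Big(\tfrac12\int\mathbf Y_s\varphi''\dd X+\kappa\varphi(0)\mathbf Y_s(0)\Big)\dd s
\]
is a continuous local martingale with that bracket. By martingale representation, as in \cite{KS,BG}, the field $\mathbf Y$ solves \eqref{eq:mild} for a white noise on an extended probability space. The contraction estimate in the proof of Lemma \ref{lemma:mom} shows that \eqref{eq:mild} has only one solution obeying \eqref{eq:mom}.
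\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:conv}]
Apply Propositions \ref{prop:le} and \ref{prop:id} to $Y=a_NZ$. The factors $r_x^{-1}$ do not affect the limit of $\langle Y_0,\varphi\rangle$. Indeed, $\log Z_0$ is $\theta$-Lipschitz, so each site carries a fraction $O(\e)$ of the nearby mass.
\end{proof}

\section{Proofs of the stochastic estimates}\label{section:stoch}
The symmetric dynamics is a stirring process. Hence $e^{t\mathsf L^{\rm sym}}\eta_B=\E\,\eta_{B_t}$, where $B_t$ is the set of positions of $|B|$ stirring particles started from $B$ \cite[Chapter VIII]{L85}. The following is our version of the semigroup comparison in \cite{Y}.

\begin{lemma}\label{lemma:semi}
We have $\|e^{\tau\mathsf L}\eta_B-e^{\tau\mathsf L^{\rm sym}}\eta_B\|_\infty\lesssim|B|N^{-1/4}$.
\end{lemma}
\begin{proof}
The difference equals $\int_0^\tau e^{(\tau-s)\mathsf L}(\mathsf L-\mathsf L^{\rm sym})e^{s\mathsf L^{\rm sym}}\eta_B\,\dd s$. The function $e^{s\mathsf L^{\rm sym}}\eta_B$ is an average of monomials of degree $|B|$. Each of them is affected by at most $2|B|$ bonds, so the integrand is $O(|B|N^{3/2})$. Finally, $N^{3/2}\tau=N^{-1/4}$.
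\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:stoch}]
By \eqref{eq:holder}, we may replace the first integral by $\int_{\delta-\tau}^{t-\tau}Y_s(0)\eta_{s+\tau,B}\,\dd s$. Write
\[
\eta_{s+\tau,B}=(e^{\tau\mathsf L}\eta_B)[\eta_s]+U_s .
\]
The variable $U_s$ is bounded, is known at time $s+\tau$, and has conditional mean zero at time $s$. So $Y_s(0)U_s$ and $Y_{s'}(0)U_{s'}$ are orthogonal when $|s-s'|>\tau$. The integral of $Y_s(0)U_s$ thus has second moment $O_\delta(\tau)$. By Lemma \ref{lemma:semi}, the remaining term is at most $\mathcal E[Y]+O(N^{-1/4})$ in $L^1$.

The same argument, applied at each $x$, handles the second integral when $Y^2$ is replaced by $(Y\wedge K)^2$ for a fixed $K$. Here we use $(Y\wedge K)^2\leq KY$. To remove the cutoff, note that
\[
Y^2-(Y\wedge K)^2\leq2Y(Y-K)_+\leq2Y\big(|Y-Y'|+(Y'-K)_+\big)
\]
for any field $Y'$. Let $Y'$ be the piecewise constant approximation of $Y$ on a fine macroscopic grid that does not depend on $N$. The integral of $Y|Y-Y'|$ is small in $L^1$ by Lemma \ref{lemma:mom}. The field $Y'$ takes boundedly many values on the domain of integration, and these are tight. So $(Y'-K)_+$ vanishes there with probability close to one when $K$ is large.
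\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:le}]
We first bound $\mathfrak e_x$ deterministically. In this step, time is measured in units of $N^{-2}$. Fix $\emptyset\neq B\subseteq[x-R,x+R]$, and split the time $k$ into $k-k^{1/2}$ and $k^{1/2}$.

By Nash's inequality, one stirring particle has transition probabilities $O(k^{-1/2})$ after the first period. Occupation variables of a symmetric exclusion process with deterministic initial data are negatively correlated \cite[Proposition VIII.1.7]{L85}. So the probability that two of the particles are then within distance $k^{1/3}$ is $O(k^{-1/6})$. In the second period, the probability that some particle moves by $k^{1/3}/3$ is also $O(k^{-1/6})$. This follows from Doob's inequality in the harmonic coordinate, whose increments are $r_x^{-1}$. Stirring particles move independently until two of them are adjacent. Therefore
\[
|e^{\tau\mathsf L^{\rm sym}}\eta_B|\leq\E|\sigma(\mathsf z)|+O(k^{-1/6}).
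\]
Here $\mathsf z$ is the position of one chosen particle after the first period, and $\sigma(z)$ is the mean spin at $z$ after running the symmetric dynamics from $\eta$ for time $k^{1/2}$.

Under that dynamics, the mean height solves $\partial_th=\frac12r_x\Delta h$. If $P$ is the transition kernel of $\frac12r_x\Delta$ at time $k^{1/2}$, then
\[
\sigma(z)=\sum_{z'}\big(P(z,z')-P(z-1,z')\big)\big(h(z')-h(z)\big).
\]
By Proposition \ref{prop:hk}, these coefficients are $O(k^{-1/2}\exp(-k^{-1/4}|z-z'|))$. Sites farther than $k$ from $x$ contribute negligibly. We conclude that
\begin{equation}\label{eq:ebound}
\mathfrak e_x[\eta]\lesssim k^{-1/6}+\sum_{z,z'\in[x-k,x+k]}\varrho_x(z,z')|h(z')-h(z)|,\qquad\sum_{z,z'}\varrho_x(z,z')|z-z'|^{1/2}\lesssim k^{-1/8},
\end{equation}
for some deterministic coefficients $\varrho_x\geq0$.

Since $\theta k\leq1$, we have $Z(x)|h(z')-h(z)|\lesssim\e^{-1}|Z(z')-Z(z)|$ for $z,z'\in[x-k,x+k]$. Insert \eqref{eq:decomp}, and apply \eqref{eq:holder} to each $Y^y$ with the weight \eqref{eq:weight}. For $t\in[\delta,T]$, this and \eqref{eq:ebound} give
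\[
w(\tfrac xN)\,\E\big[Z_t(x)\mathfrak e_x[\eta_t]\big]\lesssim_\delta k^{-1/8}\,\bM_0\sum_y\omega(y)e^{-|x-y|/N}.
\]
For $t\leq\delta$, \eqref{eq:mom} gives the same bound with $t^{-1/2}$ in place of $k^{-1/8}$, and with a constant independent of $\delta$. Hence $\mathcal E[Z]\leq(C\delta^{1/2}+C_\delta k^{-1/8})\bM_0$. Now let $\delta\to0$ slowly.
\end{proof}

\section{Proof of Theorem \ref{theorem:pin}}\label{section:pin}
Fix $\kappa>0$. For $u=(p;q)=(y,s;x,t)$ with $s<t$, write $|u|:=t-s$. We call $u$ rational if its four coordinates are rational.

\subsection{Known results}
We use two facts about the equation without a source.

\smallskip\noindent\textbf{(K1)} \cite{ACQ,CG,CGH} Uniformly in $t\geq1$ and $x,y\in\R$,
\[
\E\Big|\log\bZ(y,0;x,t)+\frac t{24}+\frac{(x-y)^2}{2t}\Big|\lesssim t^{1/3}.
\]
The variables $t^{-1/3}\sup_x\{\log\bZ(0,0;x,t)+\frac t{24}+\frac{x^2}{4t}\}$, $t\geq1$, are tight. By time reversal, the same holds when the initial point varies.

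\smallskip\noindent\textbf{(K2)} \cite{Wu} Let $T_n\to\infty$ and $\lambda_n:=2^{1/3}T_n^{2/3}$. The field
\[
2^{1/3}T_n^{-1/3}\big\{\log\bZ(\lambda_ny,T_ns;\lambda_nx,T_nt)+T_n|u|/24\big\}
\]
converges in law, locally uniformly, to the directed landscape $\cL(u)$.

\smallskip
The length $\|\zeta\|$ of a continuous path $\zeta$ is the infimum, over partitions $(t_j)$ of its time interval, of $\sum_j\cL(\zeta(t_j),t_j;\zeta(t_{j+1}),t_{j+1})$. Length is additive under concatenation. A geodesic for $u$ is a path from $p$ to $q$ of the maximal length $\cL(u)$. We use three facts about $\cL$.

\smallskip\noindent\textbf{(L1)} \cite{DOV} Almost surely, $\cL$ is continuous, and $\cL(p;q)=\max_z\{\cL(p;z,r)+\cL(z,r;q)\}$ for all intermediate times $r$. Geodesics exist for all $u$. For $y<y'$, the function $x\mapsto\cL(y',s;x,t)-\cL(y,s;x,t)$ is nondecreasing. For times in a bounded set, there is a random constant $C$ such that
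\begin{equation}\label{eq:shape}
\Big|\cL(y,s;x,t)+\frac{(x-y)^2}{t-s}\Big|\leq C\log^2(2+|x|+|y|).
\end{equation}
For fixed $u$, the geodesic $\pi_u$ is almost surely unique.

By \eqref{eq:shape}, a geodesic with endpoints in a bounded set stays within $O(|u|^{1/2})$ of the segment joining them. It follows that geodesics with convergent endpoints converge uniformly, along a subsequence, to a geodesic.

\smallskip\noindent\textbf{(L2)} \cite{BGH} Almost surely, there are $y,x$ such that two distinct geodesics join $(y,0)$ to $(x,1)$.

\smallskip\noindent\textbf{(L3)} \cite{DSV} Fix $u$ and $r\in(s,t)$. For $\rho>0$, restrict $\cL$ and $\pi_u$ to the times $[r,r+\rho]$ and recenter space at a suitable random point. Divide time, space and length by $\rho$, $\rho^{2/3}$ and $\rho^{1/3}$, and call the resulting pair $\Xi_{r,\rho}$. As $\rho\to0$, it converges in law to a pair $(\cL',\pi')$, locally uniformly in the first coordinate and uniformly in the second. Here $\cL'$ is a directed landscape on the time interval $[0,1]$. The path $\pi'$ is an $\cL'$-geodesic, and $(\pi'(0),\pi'(1))$ is the maximizer of
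\begin{equation}\label{eq:bb}
(y,x)\mapsto\mathsf B(y)-\mathsf R(y)+\cL'(y,0;x,1)-\mathsf B(x)-\mathsf R(x).
\end{equation}
In this formula, $\mathsf B$ is a two-sided Brownian motion, $\mathsf R$ is a two-sided three-dimensional Bessel process, and $\mathsf B,\mathsf R,\cL'$ are independent. For $r\neq r'$, the pair $(\Xi_{r,\rho},\Xi_{r',\rho})$ converges to two independent copies of the limit. (The scaling and shear symmetries of $\cL$ reduce general $u$ to $(0,0;0,1)$. After rescaling, the shear has slope $O(\rho^{1/3})$.)

\subsection{The first-order gain}
Couple the fields in (K2) so that they converge almost surely. For $b\in\R$, define
\[
\cL^b_n(u):=2^{1/3}T_n^{-1/3}\Big\{\int_0^1\!\!\int_0^1\log\bZ^{\kappa,\lambda_nb}(\lambda_ny+y',T_ns;\lambda_nx+x',T_nt)\,\dd y'\dd x'+\frac{T_n|u|}{24}\Big\}.
\]
Let $\cL_n$ be the same quantity with $\kappa=0$. Then $\cL_n\to\cL$. Moreover, whenever the time of $m$ lies between those of $p$ and $q$,
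\begin{equation}\label{eq:super}
\cL_n^b\geq\cL_n\qquad\text{and}\qquad\cL^b_n(p;q)\geq\cL_n^b(p;m)+\cL_n^b(m;q).
\end{equation}
The first inequality follows from \eqref{eq:dyson}. The second is proved like the superadditivity of $\Lambda$.

\begin{definition}
Property $\mathrm G(g)$ holds if, for every rational $u$ and every open interval $I$ containing the range of $\pi_u$,
\[
\liminf_{n\to\infty}\int_I\big(\cL_n^b(u)-\cL_n(u)\big)\dd b\geq g|u| .
\]
\end{definition}

\begin{lemma}\label{lemma:first}
After passing to a subsequence, $\mathrm G(\kappa)$ holds almost surely.
\end{lemma}
\begin{proof}
We claim that for fixed $p,q,b$, almost surely
\begin{equation}\label{eq:jensen}
\log\frac{\bZ^{\kappa,b}(p;q)}{\bZ(p;q)}\geq\kappa\int_s^t\frac{\bZ(p;b,r)\bZ(b,r;q)}{\bZ(p;q)}\,\dd r .
\end{equation}
Replace $\boldsymbol\delta_b$ in \eqref{eq:dyson} by a bounded approximate identity $f$. The ratio on the left becomes the mean of $\exp(\kappa\int f(\mathsf X_r)\dd r)$ under the polymer measure of \cite{AKQ}, and Jensen's inequality applies. As $f\to\boldsymbol\delta_b$, the nonnegative integrands of the series converge pointwise. Their expectations are the same expressions with $\mathsf p$ in place of $\bZ$, and the integrals and the sum of these converge. By Scheff\'e's lemma, the series and its first-order term converge in $L^1$. This proves \eqref{eq:jensen}.

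The integrand in \eqref{eq:jensen} is the density of $\mathsf X_r$ at $b$. Rescaling, we find
\[
\int_I(\cL^b_n-\cL_n)(u)\,\dd b\geq\kappa\int_s^t\!\!\int_0^1\!\!\int_0^1\mathsf P^{y',x'}_n\big(\mathsf X_{T_nr}\in\lambda_nI\big)\,\dd y'\dd x'\dd r,
\]
where $\mathsf P_n^{y',x'}$ is the polymer measure with the endpoints used in $\cL_n(u)$. Fix $r,y',x'$. The density of $\mathsf X_{T_nr}/\lambda_n$ at $z$ is
\[
\lambda_n\exp\big\{2^{-1/3}T_n^{1/3}[\cL(p;z,r)+\cL(z,r;q)-\cL(u)+o(1)]\big\},
\]
locally uniformly in $z$. The limit of the bracket is negative except at $z=\pi_u(r)$. By (K1), the prelimit bracket is at most $C_n-cz^2$ for all $z$, with $c>0$ and $C_n$ tight. So $\mathsf P_n^{y',x'}(\mathsf X_{T_nr}\in\lambda_nI)\to1$ in probability on the event that $I$ contains the range of $\pi_u$. Bounded convergence and a diagonal argument over rational $u$ and $I$ finish the proof.
\end{proof}

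For continuous, compactly supported $\varphi\geq0$, set
\[
\Phi_u(\varphi):=\liminf_{n\to\infty}\int\varphi(b)\cL_n^b(u)\,\dd b\in(-\infty,\infty].
\]
This is superadditive in $\varphi$. By \eqref{eq:super}, it is also superadditive under concatenation in $u$.

\begin{lemma}\label{lemma:path}
Suppose that $\mathrm G(g)$ holds. For every rational $u$, every continuous path $\zeta$ from $p$ to $q$ of finite length, and every $\varphi$ as above,
\[
\Phi_u(\varphi)\geq\|\zeta\|\int\varphi\,\dd b+g\int_s^t\varphi(\zeta(r))\,\dd r .
\]
\end{lemma}
\begin{proof}
Fix $\delta>0$. Take a fine rational partition $(t_j)$ of $[s,t]$. Choose rational points very close to $(\zeta(t_j),t_j)$, keeping $p$ and $q$, and let $u_j$ be the consecutive pairs. By the definition of length and the continuity of $\cL$, we can arrange that $\sum_j\cL(u_j)\geq\|\zeta\|-\delta$. By (L1), we can also arrange that $\pi_{u_j}$ stays in $I_j:=(\zeta(t_j)-\delta,\zeta(t_j)+\delta)$. Since $\cL_n^b\geq\cL_n$, property $\mathrm G(g)$ gives
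\[
\Phi_{u_j}(\varphi)\geq\cL(u_j)\int\varphi\,\dd b+g|u_j|\inf_{I_j}\varphi .
\]
Sum over $j$, and let $\delta$ and the mesh tend to zero.
\end{proof}

\subsection{Profitable detours}
Let $\pi$ be a geodesic, and let $\zeta$ be a continuous path of finite length with the same endpoints. For a continuous, compactly supported $\psi:\R\to[0,1]$, define
\[
\gamma(\pi,\zeta,\psi):=\kappa\int\big(\psi(\zeta(r))-\psi(\pi(r))\big)\dd r-\big(\|\pi\|-\|\zeta\|\big)\int\psi\,\dd b .
\]
This is the gain from taking the detour $\zeta$ with probability $\psi(b)$ when the source is at $b$. Under the scaling in (L3), both terms scale like $\rho$. This is the marginality mentioned in the introduction.

Let $\mathbb X$ be the space of pairs $(\cL,\pi)$ on the time interval $[0,1]$, where $\cL$ has the almost sure properties in (L1) up to and including \eqref{eq:shape}, and $\pi$ is a geodesic. We give $\mathbb X$ the topology of (L3). For $K>0$, let $\Gamma_K(\cL,\pi)\geq0$ be the supremum of $\gamma(\pi,\zeta,\psi)$ over all $\zeta$ and all $\psi$ supported in $(\pi(0)-K,\pi(0)+K)$.

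\begin{lemma}\label{lemma:gamma}
Each $\Gamma_K$ is lower semicontinuous on $\mathbb X$. For some $K$, we have $\mathbb P(\Gamma_K(\cL',\pi')>0)>0$.
\end{lemma}
\begin{proof}
Suppose that $(\cL^{(i)},\pi^{(i)})\to(\cL,\pi)$. Fix $\zeta$, $\psi$ and $\delta>0$. Take a partition so fine that all $\cL$-geodesics between consecutive points $(\zeta(t_j),t_j)$ stay within $\delta$ of $\zeta$. Replace the first and last of these points by the endpoints of $\pi^{(i)}$, and join consecutive points by $\cL^{(i)}$-geodesics. This gives paths $\zeta^{(i)}$ with $\lim_i\|\zeta^{(i)}\|\geq\|\zeta\|$. Also $\|\pi^{(i)}\|\to\|\pi\|$.

Fix a time $r$ inside one piece, whose limiting endpoints we call $p,q$. We claim that $\zeta^{(i)}(r)$ is bounded. Let $f(z):=\cL(p;z,r)+\cL(z,r;q)$. Define $f^+$ in the same way from the points $p^+,q^+$ one unit to the right of $p,q$. By (L1), the prelimit version of $f^+-f$ is nondecreasing. At $\zeta^{(i)}(r)$ it is at most $\cL(p^+;q^+)-\cL(p;q)+o(1)$. So if $\zeta^{(i)}(r)\to+\infty$ along a subsequence, then $f^+-f$ is bounded above on $\R$. This contradicts \eqref{eq:shape}. The case of $-\infty$ is symmetric, and the claim follows.

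Every limit point of $\zeta^{(i)}(r)$ maximizes $f$. It therefore lies on an $\cL$-geodesic, within $\delta$ of $\zeta(r)$. Fatou's lemma, followed by $\delta\to0$, gives $\liminf_i\Gamma_K(\cL^{(i)},\pi^{(i)})\geq\gamma(\pi,\zeta,\psi)$. This proves lower semicontinuity.

For the second claim, condition on $\cL'$, and take a pair $(y_*,x_*)$ as in (L2). Let $\pi$ be any geodesic for this pair. Taking its pointwise maximum or minimum with a different one, we get a geodesic $\zeta\neq\pi$ on one side of $\pi$. Choose $\psi$ strictly monotone, in the appropriate direction, on an interval containing both ranges. Then $\gamma(\pi,\zeta,\psi)>0$. By lower semicontinuity and the compactness of geodesics, $(y_*,x_*)$ has an open neighborhood $\mathcal U$ such that $\sup_K\Gamma_K(\cL',\pi)>0$ for every geodesic $\pi$ with endpoints in $\mathcal U$.

Pick $(y_0,x_0)\in\mathcal U$ with $y_0,x_0,0$ distinct. Let $\beta\in C_c^\infty(\R)$ vanish at $0$, with a unique maximum at $y_0$ and a unique minimum at $x_0$. The function \eqref{eq:bb} is bounded above. So if $\mathsf B$ is replaced by $\mathsf B+m\beta$, its maximizer lies in $\mathcal U$ for all large $m$. By the Cameron--Martin theorem, the maximizer of \eqref{eq:bb} itself lies in $\mathcal U$ with positive conditional probability.
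\end{proof}

\begin{lemma}\label{lemma:detour}
There is $c=c(\kappa)>0$ such that the following holds almost surely. Let $u$ be rational, and let $I$ be an open interval containing the range of $\pi_u$. Then there are finitely many non-overlapping segments $\pi_j$ of $\pi_u$, detours $\zeta_j$, and functions $\psi_j$ supported in $I$, such that
\[
\gamma(\pi_j,\zeta_j,\psi_j)>0\ \text{ for all }j,\qquad\sum_j\gamma(\pi_j,\zeta_j,\psi_j)\geq c|u| .
\]
\end{lemma}
\begin{proof}
By Lemma \ref{lemma:gamma}, there is a bounded continuous function $F$ on $\mathbb X$ with $0\leq F\leq\Gamma_K$ and $3c:=\E F(\cL',\pi')>0$. Computing two moments with (L3) and bounded convergence gives
\[
\int_s^{t-\rho}F(\Xi_{r,\rho})\,\dd r\to3c|u|\qquad\text{in }L^2\text{ as }\rho\to0 .
\]
So almost surely the integral exceeds $2c|u|$ for arbitrarily small $\rho$. The integral is the average, over $v\in[0,\rho)$, of $\rho\sum_jF(\Xi_{s+v+j\rho,\rho})$. Hence some $v$ gives non-overlapping time intervals with $\rho\sum_j\Gamma_K(\Xi_{s+v+j\rho,\rho})>2c|u|$.

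On each interval where $\Gamma_K>0$, choose a pair $(\zeta,\psi)$ that attains at least half of the supremum, and undo the rescaling. The resulting $\psi_j$ are supported within $K\rho^{2/3}$ of the range of $\pi_u$. For small $\rho$, they are supported in $I$.
\end{proof}

\subsection{The gain improves itself}
\begin{prop}\label{prop:improve}
Almost surely, for every $g\geq\kappa$, property $\mathrm G(g)$ implies $\mathrm G(g+c)$.
\end{prop}
\begin{proof}
Fix $u$ and $I$, and take $\pi_j,\zeta_j,\psi_j$, $1\leq j\leq m$, from Lemma \ref{lemma:detour}. Let $0\leq\varphi\leq\mathbf 1_I$ be continuous and compactly supported, with $\varphi=1$ on the range of $\pi_u$ and on the support of each $\psi_j$. For $S\subseteq\{1,\ldots,m\}$, let $\zeta^S$ be the path $\pi_u$ with $\pi_j$ replaced by $\zeta_j$ for $j\in S$. Put
\[
\varphi_S:=\varphi\prod_{j\in S}\psi_j\prod_{j\notin S}(1-\psi_j).
\]
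Then $\sum_S\varphi_S=\varphi$ and $\sum_{S\ni j}\varphi_S=\psi_j$. Apply Lemma \ref{lemma:path} to each pair $(\zeta^S,\varphi_S)$ and sum over $S$. This gives
\[
\Phi_u(\varphi)-\cL(u)\!\int\!\varphi\,\dd b\geq g|u|+\sum_j\Big\{g\int\big(\psi_j(\zeta_j)-\psi_j(\pi_j)\big)\dd r-\big(\|\pi_j\|-\|\zeta_j\|\big)\int\psi_j\,\dd b\Big\}.
\]
Each $\dd r$-integral is positive, because $\gamma(\pi_j,\zeta_j,\psi_j)>0$ and $\|\pi_j\|\geq\|\zeta_j\|$. Since $g\geq\kappa$, the sum is at least $\sum_j\gamma(\pi_j,\zeta_j,\psi_j)\geq c|u|$. The left side is at most $\liminf_n\int_I(\cL^b_n-\cL_n)(u)\dd b$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:pin}]
By Lemma \ref{lemma:first} and Proposition \ref{prop:improve}, almost surely $\mathrm G(g)$ holds for every $g$. Take $u=(0,0;0,1)$, and fix a bounded open interval $I$ that contains the range of $\pi_u$ with positive probability. By Fatou's lemma,
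\[
\int_I\E\big[\cL_n^b(u)-\cL_n(u)\big]\dd b\to\infty .
\]
Since $\E\cL_n(u)$ is bounded by (K1), there are deterministic $b_n\in I$ with $\E\cL_n^{b_n}(u)\to\infty$. Translation invariance and \eqref{eq:super} give
\[
2^{1/3}T_n^{-1/3}\Big(\Lambda(3T_n)+\frac{3T_n}{24}\Big)\geq\E\cL_n(b_n,-1;0,0)+\E\cL_n^{b_n}(u)+\E\cL_n(0,1;b_n,2).
\]
The first and last terms on the right are bounded by (K1). So the left side is positive for large $n$, and $\g(\kappa)>0$.

Finally, restrict the Chapman--Kolmogorov integrals at times $1$ and $t-1$ to $[0,1]$. Jensen's inequality gives $\E\log\bZ^\kappa(0,0;0,t)\geq\Lambda(t-2)-O(1)$, which proves the second claim.
\end{proof}

\section{Proof of Theorem \ref{theorem:current}}\label{section:current}
Write $\g=\g(\kappa)$, and choose the parameter of $w$ so that $a^2/2\geq\g$. We first show that $\log\bM_t$ has a good drift from every configuration. We then convert this into a bound on $J_t$.

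\subsection{Growth of the weighted mass}
Define
\[
\mathsf m_T(y):=\int\bZ^\kappa(y,0;x,T)\frac{w(x)}{w(y)}\dd x\quad(y\in\R),\qquad \mathsf m_T(\pm\infty):=\int\bZ(0,0;x,T)e^{\mp ax}\dd x .
\]

\begin{lemma}\label{lemma:cont}
For every $\delta>0$, there is $T$ such that $\E\log\mathsf m_T(y)\geq(\g-\frac1{24}-\delta)T$ for all $y\in[-\infty,\infty]$.
\end{lemma}
\begin{proof}
We use Jensen's inequality, (K1), the bound $\bZ^\kappa\geq\bZ$, and $w(x)/w(y)\geq\frac12e^{a(|y|-|x|)}$.

Suppose first that $|y|\geq a(T-2)$. Restrict $x$ to a unit interval at distance $a(T-2)$ from $y$, in the direction of the origin. The weight contributes $a^2T-O(1)$, and the displacement costs $a^2T/2+O(1)$. So
\[
\E\log\mathsf m_T(y)\geq\big(\tfrac{a^2}2-\tfrac1{24}\big)T-O(T^{1/3}).
\]
The cases $y=\pm\infty$ are the same.

Otherwise, let $s:=1+|y|/a\leq T-1$, and restrict the positions at times $s$ and $T$ to $[0,1]$. The weight contributes $a|y|-O(1)$, and the displacement costs $a|y|/2+O(1)$. So
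\[
\E\log\mathsf m_T(y)\geq\big(\tfrac{a^2}2-\tfrac1{24}\big)s+\Lambda(T-s)-O(T^{1/3}).
\]
Uniformly in $s\leq T-1$, we have $\Lambda(T-s)\geq(\g-\frac1{24})(T-s)-o(T)$. Since $a^2/2\geq\g$, the lemma follows.
\end{proof}

\begin{prop}\label{prop:block}
Let $\delta$ and $T$ be as in Lemma \ref{lemma:cont}. For all large $N$, and every initial configuration with $\bM_0<\infty$,
\[
\E\log(\bM_T/\bM_0)\geq\big(\g-\tfrac1{24}-2\delta\big)T .
\]
\end{prop}
\begin{proof}
By \eqref{eq:decomp} and Jensen's inequality,
\begin{equation}\label{eq:mix}
\E\log(\bM_T/\bM_0)\geq\sum_y\omega(y)\,\E\log\langle Y^y_T,w\rangle .
\end{equation}
Call $y$ good if $\mathcal E[Y^y]\leq\alpha_N^{1/2}$. By Proposition \ref{prop:le} and the linearity of $\mathcal E$, the other sites have $\omega$-mass at most $\alpha_N^{1/2}$. By Lemma \ref{lemma:log}, they contribute $O(\alpha_N^{1/2})$ to \eqref{eq:mix}. It therefore suffices to show that
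\begin{equation}\label{eq:goal}
\liminf_{N\to\infty}\E\log\langle Y_T^{y_N},w\rangle\geq\big(\g-\tfrac1{24}-\delta\big)T
\end{equation}
for every sequence of initial configurations and good sites $y_N$. We may assume that $y_N/N\to y\in[-\infty,\infty]$.

If $y$ is finite, then Proposition \ref{prop:id} applies with $\mu=\boldsymbol\delta_y/w(y)$. Lemma \ref{lemma:mom} with the weight \eqref{eq:weight} controls the spatial tails. So $\langle Y_T^{y_N},w\rangle\to\mathsf m_T(y)$ in law.

If $y=\pm\infty$, move the origin to $y_N$ and multiply $Y^{y_N}$ by $w(y_N/N)$. The weight becomes $w(X+y_N/N)/w(y_N/N)$, which tends to $e^{\mp aX}$. For large $N$, the defect lies outside the support of any given test function. The proofs of Propositions \ref{prop:stoch} and \ref{prop:id} then apply with the potential term absent. Again $\langle Y_T^{y_N},w\rangle\to\mathsf m_T(y)$ in law.

In both cases, the logarithms are uniformly integrable by Lemma \ref{lemma:log}. Lemma \ref{lemma:cont} now gives \eqref{eq:goal}.
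\end{proof}

From now on, $N$ is large and fixed. For both initial conditions in Theorem \ref{theorem:current}, $\bM_0$ is almost surely finite. Consider the increments $\log(\bM_{(j+1)T}/\bM_{jT})$. By the Markov property, their conditional means obey the bound of Proposition \ref{prop:block}. By Lemma \ref{lemma:log}, their second moments are bounded. The strong law for martingales gives, almost surely,
\begin{equation}\label{eq:growth}
\liminf_{j\to\infty}\frac{\log\bM_{jT}}{jT}\geq\g-\tfrac1{24}-2\delta .
\end{equation}

\subsection{From the mass to the current}
We use monotonicity only away from the defect. Give each bond $\{x,x+1\}$ with $|x|\geq R$ a Poisson clock for right jumps and one for left jumps. At their rings, the height is updated by
\begin{equation}\label{eq:update}
h(x)\mapsto\max\{h(x-1),h(x+1)\}-1\qquad\text{and}\qquad h(x)\mapsto\min\{h(x-1),h(x+1)\}+1,
\end{equation}
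respectively. Both maps are monotone and commute with adding constants. Put $j_*:=\frac14N^{3/2}$.

\begin{lemma}\label{lemma:window}
Almost surely, $\sup_{s\leq t}\{J_t-J_s-j_*(t-s)\}=o(t)$ as $t\to\infty$.
\end{lemma}
\begin{proof}
Using the same clocks, run open ASEP on $\{R+1,\ldots,R+\ell\}$ with a full reservoir on the left and an empty one on the right. Let $h^\ell$ be its height on $\{R,\ldots,R+\ell\}$.

We claim that the minimum of $h-h^\ell$ on this set never decreases. At interior bonds, this follows from \eqref{eq:update}. At the two end bonds, $h^\ell$ never increases. Suppose that the minimum is attained at $R$ and that $h(R)$ drops. Then site $R+1$ is empty in $\eta$. By minimality, it is also empty in the open system, so $h^\ell(R)$ drops too. The right end is symmetric. Away from a minimizer, $h-h^\ell$ exceeds its minimum by at least $2$. This proves the claim.

It follows that $J_t-J_s\leq J^\ell_t-J^\ell_s+O(\ell+R)$, where $J^\ell$ is the current of the open system. By the ergodic theorem, $\sup_{s\leq t}|J_s^\ell-j_\ell s|=o(t)$, where $j_\ell$ is its stationary current. Liggett \cite{L75} proved that $j_\ell\to j_*$ as $\ell\to\infty$.
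\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:current}]
Let $h^{\rm st}$ be the height of ASEP without the defect, started from $\mathbb P^0$ and using the same clocks for $|x|\geq R$. If $\eta_0\sim\mathbb P^0$, we also use the same initial configuration. For both initial conditions, $h_0\leq h_0^{\rm st}$, with equality at the origin. By \eqref{eq:update},
\[
\sup_x\big(h_t(x)-h^{\rm st}_t(x)\big)\leq S_t:=\sup_{s\leq t}\max_{|x|\leq R}\big(h_s(x)-h_s^{\rm st}(x)\big).
\]
Therefore
\[
\log\bM_t\leq\theta S_t+\nu t+\theta h_t^{\rm st}(0)+\log\big\langle e^{\theta(h^{\rm st}_t-h^{\rm st}_t(0))},w\big\rangle .
\]
The law of the last term does not depend on $t$. Its positive part is integrable, since it is controlled by the maximum of a random walk with negative drift. So this positive part is almost surely $o(t)$ along $t\in T\mathbb N$. The law of large numbers for the stationary current gives $h_t^{\rm st}(0)=-2j_*t+o(t)$. Taylor expansion gives $\nu-2\theta j_*=-\frac1{24}+O(N^{-1})$. Since $S_t$ is nondecreasing, \eqref{eq:growth} implies
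\[
\liminf_{t\to\infty}\theta S_t/t\geq\g-2\delta-O(N^{-1}).
\]
On the other hand, by Lemma \ref{lemma:window},
\[
S_t=2\sup_{s\leq t}(j_*s-J_s)+o(t)\leq2(j_*t-J_t)+o(t).
\]
Since $\theta^{-1}=N^{1/2}(1+O(N^{-1}))$, we obtain \eqref{eq:current} for large $N$, with $3\delta$ in place of $\delta$. As $\delta$ was arbitrary, the theorem follows.
\end{proof}

\appendix
\section{Heat kernel estimates}\label{section:hk}
Let $H_t(x,y)$ be $N$ times the transition probability of the walk with generator $DN^2r_x\Delta$. The bounds below are uniform in $D\in[\frac14,\frac12]$.

\begin{prop}\label{prop:hk}
Put $t_N:=t\vee N^{-2}$. For every $K>0$,
\[
H_t(x,y)+Nt_N^{1/2}|H_t(x+1,y)-H_t(x,y)|+t_N|\partial_tH_t(x,y)|\lesssim_Kt_N^{-1/2}\exp\Big(-\frac{K|x-y|}{Nt_N^{1/2}}\Big).
\]
\end{prop}
\begin{proof}
For $t\leq N^{-2}$, this follows from Poisson tail bounds. In general, the walk has constant conductances and is reversible for the weights $r_x^{-1}$, which are bounded above and below. The bound on $H$ is then the standard off-diagonal upper bound \cite{De}. The bound on $\partial_tH$ follows from it by analyticity in time \cite{Da}. Since $\partial_tH=DN^2r_x\Delta H$, this also bounds $\Delta H$. For the gradient, use
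\[
|f(x+1)-f(x)|\lesssim\ell^{-1}\max_{|z-x|\leq\ell}|f(z)|+\ell\max_{|z-x|\leq\ell}|\Delta f(z)|
\]
with $\ell=\lceil Nt_N^{1/2}\rceil$.
\end{proof}

\end{document}
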